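\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\A{\mathcal{A}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}

\title[Cogrowth of surface groups]{Transcendence of the cogrowth series of standard surface groups of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Green function of the simple random walk on a closed surface group of large genus, with its standard generators, is not algebraic. In fact it satisfies no linear differential equation with polynomial coefficients. This confirms, for these walks, a prediction of Gou\"ezel and Lalley. The result holds for every regular hyperbolic tessellation $\{p,q\}$ with $p$ and $q$ even and large. We show that the zeros and poles of an auxiliary function solve an explicit infinite system of equations. We then use this system to continue the resolvent analytically and to find, for every $r\geq1$, a simple pole whose residue is $r$ times the Euler characteristic.
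\end{abstract}

\maketitle

\section{Introduction}

\subsection{Green functions and algebraicity}
Let $\Gamma$ be a group with a finite symmetric generating set $S$, and let $w_n$ be the number of words of length $n$ over $S$ which represent the identity. The Green function is the series
$$G(z)=\sum_{n\geq0}w_nz^n.$$
Thus $G(z/|S|)$ is the generating function of the return probabilities of the simple random walk. On a vertex-transitive graph, $G$ is defined in the same way by counting closed paths based at a vertex. A power series is called D-finite if it satisfies a non-trivial linear differential equation with polynomial coefficients. Every algebraic series is D-finite \cite{Stanley}.

The Green function is algebraic for free groups and virtually free groups, see K.~Aomoto \cite{Aomoto}, W.~Woess \cite{Woess} and S.~Lalley \cite{Lalley}. Negative results have mostly been obtained in two ways. One uses the asymptotics of $w_n$, as J.~Bell and M.~Mishna do for amenable groups of superpolynomial growth \cite{BellMishna}. The other uses congruences for a specially designed generating set, as in the work of S.~Garrabrant and I.~Pak \cite{GarrabrantPak} and of C.~Bodart \cite{Bodart}.

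\medskip
After free groups, the most classical non-amenable examples are the surface groups
$$\Gamma_g=\langle a_1,b_1,\dots,a_g,b_g\mid[a_1,b_1]\cdots[a_g,b_g]\rangle,\qquad g\geq2,$$
with the standard generators $a_k^{\pm1},b_k^{\pm1}$. Their Cayley graphs belong to the family of graphs $X_{p,q}$, where $X_{p,q}$ is the $1$-skeleton of the tessellation of the hyperbolic plane by regular $p$-gons, $q$ around each vertex. The group $\Gamma_g$ corresponds to $p=q=4g$. For these graphs, there are bounds on the spectral radius \cite{BCCH}, \cite{Gouezel}, algebraic minorants of $G$ \cite{Cactus}, and numerical approximations of the spectral measure \cite{MosseriVidal}.

S.~Gou\"ezel and S.~Lalley \cite{GouezelLalley} proved that $w_{2n}\sim C\rho^{2n}n^{-3/2}$ for some $C,\rho>0$. Free groups have asymptotics of the same form, so this is no obstruction to algebraicity. In \cite[Section~1.4]{GouezelLalley}, they state that they expect the Green functions of symmetric finite range walks on cocompact Fuchsian groups to be non-algebraic, but cannot prove it. Our main result confirms this for the standard walks in large genus.

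\begin{theorem}\label{maintheorem}
There exists $M_0$ such that, for all even $p,q\geq2M_0$, the Green function of $X_{p,q}$ is not D-finite. In particular, for all but finitely many $g$, the Green function of $\Gamma_g$ with the standard generators is neither algebraic nor D-finite.
\end{theorem}

The same conclusion holds for the cogrowth series, which counts only freely reduced words. Indeed, by Grigorchuk's formula (see \cite{Bartholdi}), this series is
$$\frac{1-x^2}{1+(q-1)x^2}\,G\left(\frac{x}{1+(q-1)x^2}\right),$$
and D-finite series are stable under products and algebraic substitutions \cite{Stanley}.

The obstruction comes from analytic continuation. Let $\A$ be the adjacency operator of $X_{p,q}$. We write
$$F(E)=\frac1E\,G\left(\frac1E\right),\qquad\chi=1-\frac q2+\frac qp.$$
For $|E|>q$, $F(E)$ is the diagonal entry of $(E-\A)^{-1}$. The number $\chi<0$ is the Euler characteristic per vertex. It equals $2-2g$ for $\Gamma_g$.

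\begin{theorem}\label{theorempoles}
Let $p,q\geq2M_0$ be even. For every integer $r\geq1$, some branch of the meromorphic continuation of $F$ has a simple pole with residue $r\chi$.
\end{theorem}

An algebraic function has finitely many poles on its Riemann surface, so Theorem~\ref{theorempoles} already shows that $G$ is transcendental.

We do not compute $M_0$, and our proof does not cover small genus. It also says nothing about general step distributions or about the arithmetic nature of the spectral radius.

\subsection{Organization of the paper}
In Section~\ref{Sectionproduct}, we express $G$ through the zeros and poles of a meromorphic function $\Sigma$. We obtain conditions on $\Sigma$ by letting the rotations of the tessellation act on multivalued eigenfunctions. Such eigenfunctions, and the reality of their multipliers, were studied by R.~Kenyon for graphs on an annulus \cite{Kenyon1}, \cite{Kenyon2}. The idea of diagonalizing a rotation about a site is that of R.~Baxter's corner transfer matrices \cite{Baxter}, which have been applied numerically to hyperbolic lattices \cite{UKGN}. On the square lattice, T.~Budd used a related diagonalization to count walks by winding angle \cite{Budd}. We also use a standard reflection positivity argument, as in \cite{FILS}, and an identity of S.~Fomin \cite{Fomin}.

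In Section~\ref{Sectionsystem}, we turn these conditions into a closed system of equations. In Section~\ref{Sectioncontinuation}, we continue its solution through an infinite chain of overlapping charts. This is where $p$ and $q$ have to be large. In Section~\ref{Sectionpoles}, we find a pole in each chart, compute its residue, and prove both theorems.

\medskip
Throughout the paper, $p,q\geq8$ are even and $X=X_{p,q}$. We set
$$m_j=p/2\ \text{ for odd }j,\qquad m_j=q/2\ \text{ for even }j,\qquad M=\min(p,q)/2.$$
The notation $a\lesssim b$ stands for $a=O(b)$, and $a\asymp b$ stands for $a\lesssim b\lesssim a$.

\section{A product formula}\label{Sectionproduct}
In this section $z>0$ is small enough in terms of $p$ and $q$. A path of length $n$ has weight $z^n$. We call a function $\psi$ harmonic at a vertex if $\psi=z\A\psi$ at that vertex.

\subsection{Reduction to a line}
Fix an edge $e=\{x_0,y_0\}$. Since $q$ is even, the geodesic $L$ containing $e$ is a union of edges. We picture it horizontally, with vertices $\dots,x_1,x_0,y_0,y_1,\dots$ from left to right. Let $Y$ be the subgraph induced on the vertices strictly above $L$.

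For $j,k\geq0$, let $H(j,k)$ be the total weight of the paths of length at least $2$ from $x_j$ to $y_k$ whose inner vertices are in $Y$. Let $K'(j,k)$ be the total weight of the paths of positive length from $x_j$ to $x_k$ with no inner vertex on $L$. We set $K=I-K'$. The matrices $H$ and $K'$ have row and column sums $O(z)$, so they act on $\ell^2(\N)$ with norm $O(z)$. In particular, the symmetric operator $K$ is positive and invertible.

\begin{lemma}\label{lemmaH}
The operator $H$ is positive semi-definite, of trace class and of infinite rank.
\end{lemma}

\begin{proof}
Let $\vartheta$ be the reflection in the perpendicular bisector of $e$. Since $p$ is even, this bisector contains no vertex and crosses only edges of the form $\{w,\vartheta w\}$. Let $\A_0$ be the adjacency operator of the left half of $Y$, and let $D$ be the projection onto those of its vertices which are adjacent to their image. Separating even and odd functions, we get for $w,w'$ in the left half
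$$(I-z\A_Y)^{-1}(w,\vartheta w')=\tfrac12\left[(I-z\A_0-zD)^{-1}-(I-z\A_0+zD)^{-1}\right](w,w').$$
This kernel is positive semi-definite because $D\geq0$. Summing it over $w\sim x_j$ and $w'\sim x_k$ gives $z^{-2}H(j,k)$, so $H\geq0$. Since $L$ is a geodesic, $H(j,j)\leq(qz)^{2j+1}/(1-qz)$, and the trace is finite.

Consider a large upper half-circle centered at the midpoint of $e$. The boundaries of the faces above $L$ which meet it contain a path from some $x_j$ to some $y_k$ with inner vertices in $Y$. By taking radii far apart, we get $n$ disjoint simple paths of this kind, for any $n$. Consider the $n\times n$ minor of $H$ indexed by their endpoints. By Fomin's identity \cite[Theorem~6.1]{Fomin}, it is the signed weight of the families of paths joining these endpoints in which each path avoids the loop-erasures of the previous ones. The sign is that of the matching of the endpoints. The loop-erasures are disjoint, so planarity allows only one matching. There is at least one family, hence the minor is non-zero.
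\end{proof}

Let $\delta_0$ be the first basis vector of $\ell^2(\N)$. The spectral theorem for $K^{-1/2}HK^{-1/2}$ gives
$$h(\sigma):=z\langle\delta_0,(K-\sigma H)^{-1}\delta_0\rangle=\int\frac{d\nu(\lambda)}{1-\lambda\sigma},$$
where $\nu$ is a positive measure carried by $0$ and by a summable set of small positive eigenvalues. Thus $h$ is meromorphic on $\C$. A real number $\sigma$ is a pole exactly when $\delta_0$ is not orthogonal to $\ker(K-\sigma H)$. We will use this in the following form. If $\sigma$ is not a pole, then
\begin{equation}\label{equationsolve}
(K-\sigma H)\phi=zc\,\delta_0
\end{equation}
has a solution for every $c\in\C$, and every solution satisfies $\phi(0)=h(\sigma)c$. If $\sigma$ is a pole, then~\eqref{equationsolve} forces $c=0$.

We now define a meromorphic function on $\C\setminus\{0\}$ by
$$\Sigma(t)=\frac{1-t\,h(t+t^{-1})}{1-t^{-1}h(t+t^{-1})}.$$
For $0<t<1$, we have $h(-t-t^{-1})>0$, so $\Sigma(-t)$ is finite and positive.

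\subsection{Rotations}
Fix $0<t<1$ and write $\sigma=t+t^{-1}$. Let $o$ be either the center of a face or a vertex. In the second case, delete $o$ from the graph. Lift the graph to the universal cover of the hyperbolic plane punctured at $o$. We denote by $\mathcal K_o$ the space of harmonic functions on the lifted graph which are multiplied by $t^2$ after one clockwise turn around $o$, and which are square-summable on every sector of bounded angle.

Let $n=p$ for a face and $n=q$ for a vertex. The lifted clockwise rotation of angle $2\pi/n$ acts on $\mathcal K_o$, and its $n$th power is the scalar $t^2$. Hence $\mathcal K_o$ is spanned by eigenvectors of this rotation, with eigenvalues $\beta$ satisfying $\beta^n=t^2$.

Suppose that $o$ is either $x_0$ or the center of the face below $e$, and let $\psi\in\mathcal K_o$. Let $\phi_x\in\ell^2(\N)$ be its restriction to a fixed lift of the ray $(x_k)$, with $\phi_x(0)=0$ if $o=x_0$. Continuing $\psi$ above and below $o$ gives two determinations on the ray $(y_k)$, which we write as $t\phi_y$ and $t^{-1}\phi_y$ respectively. Since $qz<1$, square-summable data on $L$ have a unique square-summable harmonic extension to each half-plane, given by the sum over paths. So $\mathcal K_o$ is identified with the space of pairs $(\phi_x,\phi_y)$ for which harmonicity also holds along $L$.

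\begin{lemma}\label{lemmaface}
Let $o$ be the center of a face. If $\Sigma(t)=-\Sigma(-t)$, then $(t/\Sigma(-t))^p=t^2$. Otherwise, $\mathcal K_o=\{0\}$.
\end{lemma}

\begin{proof}
We can assume that the face is the one below $e$, so that $e$ passes above $o$. Write $a=\phi_x(0)$ and $b=\phi_y(0)$. Harmonicity along $L$ reads
$$K\phi_x-\sigma H\phi_y=ztb\,\delta_0,\qquad K\phi_y-\sigma H\phi_x=zt^{-1}a\,\delta_0,$$
or equivalently
\begin{equation}\label{equationface}
(K\mp\sigma H)(\phi_x\pm\phi_y)=z(tb\pm t^{-1}a)\delta_0.
\end{equation}
By~\eqref{equationsolve}, the lower signs give $a=\Sigma(-t)b$. If $b\neq0$, then $tb+t^{-1}a\neq0$, so $\sigma$ is not a pole of $h$, and the upper signs give $\Sigma(t)=-a/b=-\Sigma(-t)$.

Assume that $\Sigma(t)=-\Sigma(-t)$. Then $\sigma$ is not a pole, since $\Sigma(t)=t^2>0$ at a pole. Solving~\eqref{equationface} with $b=1$ and $a=\Sigma(-t)$ gives a pair which does take the values $a$ and $b$ at $0$. Thus some element of $\mathcal K_o$, and hence some eigenvector of the rotation, has $b\neq0$. The rotation moves $x_0$ to $y_0$ along $e$, so the eigenvalue is $tb/a=t/\Sigma(-t)$. This proves the first claim.

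Assume now that $\Sigma(t)\neq-\Sigma(-t)$. Then every $\psi\in\mathcal K_o$ vanishes above $x_0$ and $y_0$. By rotation, it vanishes above all the vertices of the face. Let $o'$ be the center of an adjacent face. The coverings associated with $o$ and $o'$ agree once the common edge is removed. Since $\psi$ vanishes above both ends of this edge, it also defines an element of $\mathcal K_{o'}$. By symmetry, it then vanishes above the vertices of the second face. Going from face to face, we get $\psi=0$.
\end{proof}

\begin{lemma}\label{lemmavertex}
If $\Sigma(t)=\Sigma(-t)$, then $\Sigma(-t)^q=t^2$.
\end{lemma}

\begin{proof}
Take $o=x_0$. Let $w_0,\dots,w_q$ be consecutive lifted neighbors of $o$ in clockwise order, from $y_0$ reached from below to $y_0$ reached from above. Write $b=\phi_y(0)$, so that $\psi(w_0)=t^{-1}b$ and $\psi(w_q)=tb$. No harmonicity is required at $x_0$, so the conditions defining $\mathcal K_o$ are $\phi_x(0)=0$ and
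$$(K\mp\sigma H)(\phi_x\pm\phi_y)=zc\,\delta_0$$
for some $c\in\C$. Evaluating $K\phi_x-\sigma H\phi_y$ at $0$ shows that $c=-\sum_{k=1}^{q-1}\psi(w_k)$. By~\eqref{equationsolve}, we also have $b=-h(-\sigma)c$.

The assumption is equivalent to $h(\sigma)=-h(-\sigma)$. Hence, solving the two equations with $c=1$ gives $\phi_x(0)=0$. So some eigenvector of the rotation has $c\neq0$. If $\beta$ is its eigenvalue, then
$$\Sigma(-t)=\frac{c-tb}{c-t^{-1}b}=\frac{\psi(w_1)+\dots+\psi(w_q)}{\psi(w_0)+\dots+\psi(w_{q-1})}=\beta,$$
and $\beta^q=t^2$.
\end{proof}

\subsection{Zeros and poles}
Let $G_1(z)$ be the total weight of all paths from $x_0$ to $y_0$.

\begin{proposition}\label{propproduct}
There is an infinite summable sequence $1>a_1>a_2>\dots>0$ such that
\begin{equation}\label{equationproduct}
\Sigma(t)=\prod_{k\geq1}\left(\frac{1-a_k/t}{1-a_kt}\right)^{(-1)^k}
\end{equation}
and
\begin{equation}\label{equationGreen}
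z\big(G(z)\pm G_1(z)\big)=\sum_{k\geq1}(-1)^{k-1}\frac{a_k}{1\mp a_k}.
\end{equation}
Moreover, $a_1$ tends to $0$ as $z$ tends to $0$.
\end{proposition}

\begin{proof}
We first show that $\nu$ has infinitely many atoms. Otherwise, $\Sigma(t)+\Sigma(-t)$ is a rational function, which is non-zero since $\Sigma(\pm1)=1$. By Lemma~\ref{lemmaH}, we can then find $0<t<1$ such that $\Sigma(t)\neq-\Sigma(-t)$, such that $\sigma=t+t^{-1}$ is not a pole of $h$, and such that $K-\sigma H$ has a non-zero kernel vector $\phi$. Then $\phi(0)=0$, and $\phi_x=\phi_y=\phi$ solves~\eqref{equationface}. This contradicts Lemma~\ref{lemmaface}.

Let $\lambda_1>\lambda_2>\cdots$ be the positive atoms. Define $s_k\in(0,1)$ by $s_k+s_k^{-1}=\lambda_k^{-1}$, and let $s_0=1$. The sequence $(s_k)$ is summable. On $(s_k,s_{k-1})$, the function $h(t+t^{-1})$ decreases from $+\infty$ to $-\infty$, or to $h(2)<1$ if $k=1$. It therefore equals $t$ at some point of this interval and $t^{-1}$ at some smaller point. These points are a pole and a zero of $\Sigma$.

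Move all the atoms after the $N$th one to $0$, and denote the resulting functions by $h_N$ and $\Sigma_N$. The same argument gives a pole $a_{2k-1}^N$ and a smaller zero $a_{2k}^N$ of $\Sigma_N$ in $(s_k,s_{k-1})$, for $k\leq N$. Since $h_N(\infty)>0$, there is one more pole $a_{2N+1}^N\in(0,s_N)$. Let
$$W(t)=\big(1-t\,h_N(t+t^{-1})\big)\prod_{k\leq N}\big(1-\lambda_k(t+t^{-1})\big).$$
Then $t^NW(t)$ is a polynomial of degree at most $2N+1$. We know $2N+1$ of its roots, namely the $a_{2k}^N$ and the $1/a_{2k-1}^N$. Since $\Sigma_N(t)=W(t)/W(1/t)$, this proves~\eqref{equationproduct} for $\Sigma_N$, with $2N+1$ factors. Along a subsequence, each $a_k^N$ has a limit $a_k$, and~\eqref{equationproduct} follows by dominated convergence. The pole and the zero of $\Sigma$ found in $(s_k,s_{k-1})$ can only be $a_{2k-1}$ and $a_{2k}$, so the inequalities remain strict. For fixed $\epsilon>0$, we have $h(t+t^{-1})=O(z)$ on $[\epsilon,1]$, so $a_1<\epsilon$ for small $z$.

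Finally, we reduce $I-z\A$ to the line $L$ and separate even and odd functions. This gives
$$z(G\pm G_1)=z\big\langle\delta_0,(K\mp2H\mp z\delta_0\delta_0^*)^{-1}\delta_0\big\rangle=\frac{h(\pm2)}{1\mp h(\pm2)}.$$
By the definition of $\Sigma$, the right-hand side is the value of $\mp\frac12t\Sigma'(t)/\Sigma(t)$ at $t=\pm1$. Computing this value from~\eqref{equationproduct} yields~\eqref{equationGreen}.
\end{proof}

\section{An infinite system of equations}\label{Sectionsystem}
From now on, implicit constants are absolute unless we say otherwise.

\subsection{Separated configurations}
We write
$$\eta(a)=\frac1a-a,\qquad\kappa(a,b)=\frac{1-b^2/a^2}{1-a^2b^2}.$$
A configuration is a pair of sequences $(c_j)_{j\geq1}$, $(t_j)_{j\geq1}$ of complex numbers of modulus at most $2$, different from $0$ and $\pm1$. We set
$$u_j=\frac{\eta(c_j)}{\eta(t_j)},\qquad v_j=\frac{\eta(t_j)}{\eta(c_{j+1})},\qquad P_0=1,\qquad P_j=\frac{c_j}{P_{j-1}}.$$
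The configuration is called $\delta$-separated if $|u_j|,|v_j|\leq\delta$ and $1/2\leq|v_j/u_j|\leq2$ for all $j$. Here $\delta$ is always smaller than a suitable absolute constant. For $k\leq j$, let $\rho_{jk}=\eta(c_k)/\eta(t_j)$ and $\kappa_{jk}=\kappa(c_k,t_j)$. For $k>j$, let $\rho_{jk}=\eta(t_j)/\eta(c_k)$ and $\kappa_{jk}=\kappa(t_j,c_k)$. Using principal branches, we define
$$D_j=\sum_{k\geq1}\artanh\rho_{jk},\qquad S_j=-\frac12\sum_{k\geq1}(-1)^{j-k}\log\kappa_{jk}.$$

\begin{lemma}\label{lemmaneighbors}
For a $\delta$-separated configuration, these series converge geometrically, and
$$D_j=u_j+v_j+O(\delta|u_j|),\qquad S_j=t_j(c_ju_j-c_{j+1}v_j)+O(\delta|u_j|).$$
\end{lemma}

\begin{proof}
We have $\rho_{jj}=u_j$ and $\rho_{j,j+1}=v_j$. Each further step of $k$ away from these two indices multiplies $|\rho_{jk}|$ by at most $\delta^2$. Moreover, with $\rho=\eta(a)/\eta(b)$, we have $b/a=ab+\rho(1-b^2)$ and $1-a^2b^2=(1-b^2)(1+ab\rho)$. Hence
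$$\kappa(a,b)=\frac{1-ab\rho-\rho^2(1-b^2)}{1+ab\rho},$$
so that $\log\kappa(a,b)=-2ab\rho+O(|\rho|^2)$ when $|a|,|b|\leq2$ and $\rho$ is small. Summing over $k$ gives both estimates.
\end{proof}

Since $\kappa(t,c)=-(c/t)^2\kappa(c,t)$, we also have
\begin{equation}\label{equationflip}
\prod_{k\geq1}\kappa(t_j,c_k)^{(-1)^k}=
\begin{cases}
(P_je^{-S_j})^2&\text{for even }j,\\
-t_j^2\,(P_je^{-S_j})^{-2}&\text{for odd }j.
\end{cases}
\end{equation}

\begin{definition}
A separated configuration is a solution if, for all $j\geq1$,
\begin{equation}\label{system}
D_j=0,\qquad t_j^2=(P_je^{-S_j})^{2m_j}.
\end{equation}
With a solution, we associate the numbers
$$F_0=\sum_{k\geq1}\frac1{\eta(c_k)},\qquad F_1=\sum_{k\geq1}(-1)^{k-1}\frac{c_k}{\eta(c_k)},\qquad E=\frac{1+qF_1}{F_0}.$$
\end{definition}

By separation,
\begin{equation}\label{equationsizeF}
F_0=\frac{1+O(\delta^2)}{\eta(c_1)}\neq0,\qquad|F_1|\leq3|F_0|.
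\end{equation}
Changing the sign of any $t_j$ preserves~\eqref{system} and does not change $S_j$, $F_0$ or $E$.

\subsection{The solution given by the graph}

\begin{proposition}\label{propphysical}
For small $z>0$, there is a real solution with $c_k=(-1)^{k-1}a_k$ and $t_j\in(a_{j+1},a_j)$. It satisfies $E=1/z$ and $F_0=F(E)$. As $z$ tends to $0$, $u_j$ tends to $0$ and $v_j/u_j$ tends to $-1$, uniformly in $j$.
\end{proposition}

\begin{proof}
On $(a_{j+1},a_j)$, the function $\Sigma(t)/\Sigma(-t)$ has sign $(-1)^j$. It has a zero at one end of this interval and a pole at the other. We can thus choose $t_j$ in the interval with $\Sigma(t_j)=(-1)^j\Sigma(-t_j)$. Let $\beta_j=\Sigma(-t_j)$ for even $j$ and $\beta_j=t_j/\Sigma(-t_j)$ for odd $j$. Lemmas~\ref{lemmaface} and~\ref{lemmavertex} give $t_j=\beta_j^{m_j}$.

Write $\epsilon_k=(-1)^{j-k}$. By~\eqref{equationproduct},
$$\beta_j=|P_j|\prod_{k\leq j}(1+t_j/a_k)^{\epsilon_k}\prod_{k>j}(1+a_k/t_j)^{\epsilon_k}\prod_{k\geq1}(1+a_kt_j)^{-\epsilon_k}.$$
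Each of the three products is an alternating product of a monotone sequence in $[1,2]$, hence is at most $2$. Therefore
$$|P_jP_{j+1}|=a_{j+1}<t_j\leq(8|P_j|)^{m_j}.$$
Since $m_j\geq4$ and $P_1=a_1$ is small, induction shows that $|P_j|$ decreases. It follows that
$$\frac{a_{j+1}}{a_j}<\frac{t_j}{a_j}\leq\frac{8^4|P_j|^4}{|P_jP_{j-1}|}\leq8^4a_1^2=:\delta.$$
For $0<b<a<1$, we have $\eta(a)/\eta(b)\leq b/a$. Thus $|u_j|\leq\delta$, $|u_jv_j|\leq\delta$ and $|v_j|<1$.

By~\eqref{equationproduct} again, $2D_j=\log|\Sigma(t_j)/\Sigma(-t_j)|=0$. The terms of $D_j$ with $k\leq j$ add up to $(1+O(\delta))u_j$. By convexity of $\artanh$ on $[0,1)$, the others add up to $(1+O(\delta))\artanh v_j$. Hence $v_j=-(1+O(\delta))u_j$, and the configuration is separated.

The left-hand side of~\eqref{equationflip} is $\Sigma(t_j)\Sigma(-t_j)=(-1)^j\Sigma(-t_j)^2$. So $\beta_j^2=(P_je^{-S_j})^2$, which proves~\eqref{system}. Finally,~\eqref{equationGreen} gives $F_0=zG$ and $F_1=zG_1$. Since $G=1+qzG_1$, we get $E=1/z$.
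\end{proof}

\section{Analytic continuation}\label{Sectioncontinuation}
In the rest of the paper $M$ is large. We denote by $o(1)$ a quantity bounded by a function of $M$ alone which tends to $0$ as $M$ tends to infinity. In particular, such bounds are uniform in all indices and parameters.

Here is the idea of the construction. Separation says that the sequence
$$|\eta(c_1)|,\ |\eta(t_1)|,\ |\eta(c_2)|,\ |\eta(t_2)|,\dots$$
grows quickly. In Proposition~\ref{propphysical}, all the variables are close to $0$, where $\eta$ is large. But separation also allows an initial segment of the variables to be close to $1$, where $\eta$ is small. We will move the pairs $(c_j,t_j)$ from $0$ to $1$, one after the other. In the $r$th chart, the first $r-1$ pairs have already arrived, and the parameter is $\tau=-\log t_r$. When $\tau$ comes close to $i\pi$, we change the sign of $t_r$ and pass to the next chart. When $\tau$ tends to $0$ instead, $c_1,\dots,c_r$ all tend to $1$ and $F_0$ has a pole.

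\subsection{Coordinates}
Fix $r\geq1$ and write $m=m_r$. Consider the open set of $\tau\in\C$ such that
$$\re\tau>-\frac12,\qquad|\im\tau|<4+\frac{\re\tau}4,\qquad|\cosh\tau|>\frac12,\qquad|\tau\pm i\pi|>\frac{\sqrt M}m,$$
and, only when $r\geq2$, such that $|\tau|<\frac35m\log M$. We denote by $\Omega_r$ the connected component of $0$ in this set. For $r\geq2$, it depends only on the parity of $r$. On $\Omega_r$, we have $|\tau|\leq\frac54\re\tau+O(1)$, and so
\begin{equation}\label{equationdomain}
|\tanh\tau|\lesssim1,\qquad|\cosh\tau|\gtrsim e^{4|\tau|/5},\qquad|\sinh2\tau|\gtrsim\frac{\sqrt M}m|\tau|e^{|\tau|}.
\end{equation}

Let $\mathcal B$ be the open ball of radius $1/10$ in the space of bounded complex sequences $(\xi_j,\zeta_j)_{j\geq1}$, with the supremum norm. Given $\tau\in\Omega_r\setminus\{0\}$ and a point of $\mathcal B$, we construct a configuration satisfying
\begin{equation}\label{equationzeta}
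v_j=-(1+\zeta_j)u_j\qquad\text{for all }j.
\end{equation}
\begin{enumerate}
\item We set $t_r=e^{-T_r}$ and $c_r=e^{-\alpha_r}$, where
$$T_r=\tau,\qquad\alpha_r=(1+\xi_r)\frac\tau m\tanh\tau.$$
\item For $j=r-1,\dots,1$, we set
$$u_j=\frac{i\pi}{m_j}\cdot\frac{1+\xi_j}{1+(1+\zeta_j)c_{j+1}}.$$
Together with~\eqref{equationzeta}, this prescribes $\eta(t_j)=v_j\eta(c_{j+1})$ and $\eta(c_j)=u_j\eta(t_j)$. We take the roots $t_j=e^{-T_j}$ and $c_j=e^{-\alpha_j}$ with $T_j$ and $\alpha_j$ close to $0$.
\item For $j=r,r+1,\dots$, we let $c_{j+1}$ be the root close to $0$ of $\eta(c_{j+1})=\eta(t_j)/v_j$, where $v_j$ is given by~\eqref{equationzeta}. We then set
$$t_{j+1}=\big((1+\xi_{j+1})P_{j+1}\big)^{m_{j+1}}.$$
\end{enumerate}
For $j\leq r$, we write $\Lambda_j=\sum_{k\leq j}(-1)^{j-k}\alpha_k$, so that $P_j=e^{-\Lambda_j}$.

\begin{lemma}\label{lemmacoordinates}
These rules define an $O(1/M)$-separated configuration, whose entries are holomorphic in $(\tau,\xi,\zeta)$. We have $|u_r|\lesssim|\tau|/m$ and $|c_{r+1}|\lesssim M^{-1/2}$. If $r\geq2$, then $e^{|\alpha_r|}\leq M^{7/10}$, and for $j<r$,
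$$|u_j|\asymp1/m_j,\qquad T_j=o(1),\qquad|\alpha_j|\asymp|u_jT_j|.$$
\end{lemma}

\begin{proof}
We follow the three steps. By~\eqref{equationdomain}, $|\alpha_r|\lesssim|\tau|/m$. Since $\eta(e^{-s})=2\sinh s$, we get
\begin{equation}\label{equationur}
|u_r|=\left|\frac{\sinh\alpha_r}{\sinh\tau}\right|\lesssim\frac{|\tau|e^{|\alpha_r|}}{m|\cosh\tau|}\lesssim\frac{|\tau|}me^{-|\tau|/2}\lesssim\frac1M.
\end{equation}
If $|\tau|\leq\sqrt m$, then $\alpha_r=o(1)$ and $\alpha_r\neq0$. Otherwise, $\tanh\tau=1+o(1)$ and $|\arg\tau|\leq\frac14+o(1)$, so $|\arg\alpha_r|<\frac12$. In both cases $|c_r|\leq2$ and $c_r\neq\pm1$. Also $|1+(1+\zeta)c_r|\geq\frac12$ whenever $|\zeta|<1/10$. Indeed, $|c_r|\leq1/e$ if $\re\alpha_r\geq1$, and $(1+\zeta)c_r$ has positive real part otherwise. If $r\geq2$, the upper bound on $|\tau|$ gives $|\alpha_r|\leq\frac7{10}\log M$.

In the second step, it follows that $|u_{r-1}|\asymp1/m_{r-1}$ and $\eta(t_{r-1})=O(M^{-3/10})$. Thus $T_{r-1}$ and $\alpha_{r-1}$ are well defined and satisfy the stated bounds. The remaining $j<r$ follow by downward induction, since $c_{j+1}$ is then close to $1$. The $|\alpha_j|$ with $j<r$ decrease by a factor $O(M^{-2})$ at each downward step, so $P_r=(1+o(1))c_r$.

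In the third step,~\eqref{equationdomain} and~\eqref{equationur} give
$$\frac1{|\eta(c_{r+1})|}\lesssim\frac{|\tau|e^{|\alpha_r|}}{m|\sinh2\tau|}\lesssim M^{-1/2}e^{-2|\alpha_r|}.$$
So $c_{r+1}$ is well defined and obeys the same bound. Hence $|P_{r+1}|\lesssim M^{-1/2}|P_r|\lesssim M^{-1/2}$. Let $j>r$, and assume that $|P_j|\leq\min(|P_{j-1}|,|P_{r+1}|)$. Since $m_j$ is large, $|t_j|\leq|P_j|^5$. Therefore
$$|u_j|\leq\frac{2|t_j|}{|P_jP_{j-1}|}\leq2|P_j|^3\lesssim M^{-3/2}.$$
It follows that $|c_{j+1}|\leq|t_j|$ and $|P_{j+1}|\leq|P_j|^4$, which completes the induction. All the roots that we have chosen are simple and depend holomorphically on the data.
\end{proof}

\subsection{Solving the system}
We impose the equations $D_j=0$ for all $j$, together with
\begin{equation}\label{chartsystem}
\begin{cases}
m_j(\Lambda_j+S_j)=T_j+i\pi&\text{for }j<r,\\
m_r(\Lambda_r+S_r)=\tau,\\
1+\xi_j=e^{-S_j}&\text{for }j>r.
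\end{cases}
\end{equation}
They imply~\eqref{system}.

\begin{proposition}\label{propchart}
For every $\tau\in\Omega_r\setminus\{0\}$, these equations have a unique solution $(\xi,\zeta)$ of norm at most $1/20$. It has norm $o(1)$ and depends holomorphically on $\tau$. The corresponding $c_k$ are even functions of $\tau$ for $|\tau|<1/10$.
\end{proposition}

\begin{proof}
We show that, after normalization, the equations take the form $\zeta_j=o(1)$ and $\xi_j=o(1)$ on the whole of $\mathcal B$. First, Lemma~\ref{lemmaneighbors} and~\eqref{equationzeta} give
$$-D_j/u_j=\zeta_j+o(1).$$
For $j>r$, we have $1+\xi_j-e^{-S_j}=\xi_j+o(1)$.

For $j<r$, Lemma~\ref{lemmacoordinates} gives $\Lambda_j=o(1/m_j)$, and both $c_j$ and $t_j$ are $1+o(1)$. By construction, $u_j-c_{j+1}v_j=i\pi(1+\xi_j)/m_j$. Lemma~\ref{lemmaneighbors} thus yields
$$\frac{m_j(\Lambda_j+S_j)-T_j}{i\pi}-1=\xi_j+o(1).$$

Consider now $j=r$. If $r\geq2$, then $|\alpha_{r-1}|\lesssim M^{-2}|\alpha_r|e^{|\alpha_r|}=o(|\tau|/m)$. So in all cases $\Lambda_r=\alpha_r+o(|\tau|/m)$. Since $c_{r+1}=o(1)$, we have $S_r=t_rc_ru_r+o(|\tau|/m)$. By~\eqref{equationdomain},
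$$t_rc_ru_r=\frac{e^{-\tau}}{\sinh\tau}\Big(\alpha_r+O\big(|\alpha_r|^2e^{2|\alpha_r|}\big)\Big)=\alpha_r(\coth\tau-1)+O\left(\frac{|\tau|}{m^2}\right).$$
Hence $\Lambda_r+S_r=\alpha_r\coth\tau+o(|\tau|/m)$, that is,
$$\frac m\tau(\Lambda_r+S_r)-1=\xi_r+o(1).$$

The system is therefore a fixed point equation $(\xi,\zeta)=\mathcal N_\tau(\xi,\zeta)$, where $\mathcal N_\tau$ has norm $o(1)$ on $\mathcal B$ and its coordinates are holomorphic in $(\tau,\xi,\zeta)$. By Cauchy's estimate on complex lines, $\mathcal N_\tau$ is a contraction of the closed ball of radius $1/20$. Its fixed point is a uniform limit of iterates, hence is holomorphic in $\tau$.

Finally, let $|\tau|<1/10$. Replacing $\tau$ by $-\tau$ inverts $t_r$ and leaves all the other entries of the configuration unchanged. We have $\kappa(c,1/t)=c^{-4}/\kappa(c,t)$ and $\kappa(1/t,c)=1/\kappa(t,c)$. So $D_r$ and $\Lambda_r+S_r$ change sign, and the equations are preserved. The last claim follows from uniqueness.
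\end{proof}

We call this family of solutions the $r$th chart. We denote by $E_r(\tau)$ and $F_{0,r}(\tau)$ the corresponding values of $E$ and $F_0$. They are holomorphic on $\Omega_r\setminus\{0\}$.

\subsection{Gluing the charts}

\begin{lemma}\label{lemmafirstchart}
We have $F_{0,1}=F\circ E_1$ on a non-empty open subset of $\Omega_1$.
\end{lemma}

\begin{proof}
Take the solution of Proposition~\ref{propphysical}, and change signs so that $t_j=(P_je^{-S_j})^{m_j}$ for all $j$. Let $\alpha_1=-\log a_1$ and $\tau=m_1(\alpha_1+S_1)$. Define $\xi_1$ by step (1), $\zeta_j$ by~\eqref{equationzeta}, and $\xi_j=e^{-S_j}-1$ for $j>1$. As $z$ tends to $0$, $\tau$ tends to $+\infty$ along the real axis and $(\xi,\zeta)$ tends to $0$ in norm. For small $z$, uniqueness shows that this solution belongs to the first chart. Thus $E_1(\tau)=1/z$ and $F_{0,1}(\tau)=F(1/z)$. These uncountably many values of $\tau$ accumulate at one of them, and the identity theorem concludes the proof.
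\end{proof}

We set
$$\tau_r^*=i\pi-\frac{i\pi\sqrt M}{2m_r},\qquad\Delta_r=\left\{\tau:\left|\tau-\tfrac12m_r\log M\right|\leq m_r\right\}.$$
The disc $\Delta_r$ is contained in $\Omega_r$, since it is joined to $0$ along the real axis. The point $\tau_r^*$ also lies in $\Omega_r$. To reach it, follow the segments from $0$ to $1$, then to $1+i\pi$, then to $i\pi+\pi\sqrt M/(2m_r)$, and finish with a quarter of a circle around $i\pi$.

\begin{proposition}\label{propgluing}
There is a non-constant holomorphic map $\tau\mapsto\tau'$, from a neighborhood of $\tau_r^*$ to $\Delta_{r+1}$, such that
$$E_r(\tau)=E_{r+1}(\tau'),\qquad F_{0,r}(\tau)=F_{0,r+1}(\tau').$$
\end{proposition}

\begin{proof}
Consider the solution of the $r$th chart for $\tau$ sufficiently close to $\tau_r^*$. Replace $t_r$ by $-t_r=e^{-T}$, where $T=\tau-i\pi=o(1)$. Since $(\xi,\zeta)=o(1)$, we then have
$$\alpha_r=(1+o(1))\frac{i\pi}{m_r}T,\qquad u_r=(1+o(1))\frac{i\pi}{m_r},$$
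and therefore
$$c_{r+1}=(1+o(1))\frac{v_r}{2T}=(1+o(1))M^{-1/2}.$$
Let $\alpha_{r+1}=-\log c_{r+1}=\frac12\log M+o(1)$, and define
$$\tau'=m_{r+1}(\alpha_{r+1}-\Lambda_r+S_{r+1})=m_{r+1}\left(\tfrac12\log M+o(1)\right).$$
Then $\tau'\in\Delta_{r+1}$, and $e^{-\tau'}=t_{r+1}$ by the last line of~\eqref{chartsystem}.

Our configuration is now the one produced by steps (1)--(3) at rank $r+1$ with parameter $\tau'$. The coordinates are the same as before, except for $\xi_r$ and $\xi_{r+1}$, whose new values are given by
$$1+\xi_r=\frac{m_r}{i\pi}(u_r-c_{r+1}v_r),\qquad1+\xi_{r+1}=\frac{m_{r+1}\alpha_{r+1}}{\tau'\tanh\tau'}.$$
Both new values are $o(1)$. The equations~\eqref{chartsystem} at rank $r+1$ hold: for $j=r$ because $\tau=T+i\pi$, for $j=r+1$ by the definition of $\tau'$, and for the other $j$ because they are unchanged. By uniqueness, this is the solution of the $(r+1)$th chart at $\tau'$. In particular $\tau'$ determines $e^{-\tau}$, so it is not constant.
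\end{proof}

\section{From poles to transcendence}\label{Sectionpoles}

\subsection{Computation of the residues}
We fix $p$ and $q$ with $M$ large enough, and work in the $r$th chart with $0<|\tau|<1/10$. In this section, implicit constants may depend on $p$ and $q$, but not on $r$. A dot denotes the derivative with respect to $\tau$.

By Lemma~\ref{lemmacoordinates}, $|\alpha_1|<|T_1|<\dots<|\alpha_r|<|T_r|$. The functions $\alpha_r/\tau^2$ and $\alpha_k/\alpha_{k+1}$, for $k<r$, are bounded away from $0$ and have modulus at most $1/2$. They extend holomorphically to $\tau=0$, as do all the $c_k$. By~\eqref{equationsizeF} and Cauchy's estimate, we get for $0<|\tau|\leq1/20$ and $k\leq r$
\begin{equation}\label{equationalpha}
\frac{\dot\alpha_k}{\alpha_k}=\frac2\tau+O(r),\qquad\frac1{|F_0|}\lesssim2^{-r}|\tau|^2.
\end{equation}
Moreover, $F_0$ has a pole of order exactly $2$ at $0$, and $E$ extends holomorphically there.

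\begin{proposition}\label{propidentity}
For $0<|\tau|\leq1/20$,
$$F_0\,\dot E=\chi\sum_{k=1}^r\frac{\dot\alpha_k}{\alpha_k}+O(1).$$
\end{proposition}

\begin{proof}
We will apply the residue theorem to a function whose possible poles at the points $\pm T_j$ are cancelled by the equations of the system. For $|s|<3/5$, let
$$U(s)=\prod_{k\geq1}\frac{\eta(c_k)-\eta(e^{-s})}{\eta(c_k)+\eta(e^{-s})},\qquad V(s)=\prod_{k\geq1}\kappa(e^{-s},c_k)^{(-1)^k}.$$
Both functions are inverted by $s\mapsto-s$. The factors with $k>r$ have no zero and no pole in this disc. For $k\leq r$, the factors are, before taking the power $(-1)^k$ in $V$,
$$\frac{\sinh\alpha_k-\sinh s}{\sinh\alpha_k+\sinh s}\qquad\text{and}\qquad e^{2s}\,\frac{\sinh(\alpha_k-s)}{\sinh(\alpha_k+s)}.$$
Each has a simple zero at $\alpha_k$ and a simple pole at $-\alpha_k$.

Let $\theta_j=4/q$ for even $j$ and $\theta_j=2-4/p$ for odd $j$. For $1\leq j\leq r$, we have $U(T_j)=(-1)^je^{-2D_j}=(-1)^j$. By~\eqref{equationflip} and~\eqref{chartsystem}, $V(T_j)e^{\theta_jT_j}$ does not depend on $\tau$. We differentiate these two relations and eliminate $\dot T_j$. This shows that the odd function of $s$
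$$\omega_\theta=(\partial_s\log V+\theta)\,\partial_\tau\log U-\partial_s\log U\,\partial_\tau\log V$$
vanishes at $\pm T_j$ when $\theta=\theta_j$. We consider the even function
$$\Psi=\omega_{\theta_0}\,\frac{U+1}{U-1}-\omega_{\theta_1}\,\frac{U-1}{U+1}.$$

\medskip
We first study the annulus $2/5<|s|<3/5$. There, $U=(-1)^re^{-2\Theta}$ with
$$\Theta=\sum_{k\leq r}\artanh\frac{\eta(c_k)}{\eta(e^{-s})}+\sum_{k>r}\artanh\frac{\eta(e^{-s})}{\eta(c_k)}.$$
By~\eqref{equationzeta}, $\eta(t_r)^2=-(1+o(1))\eta(c_r)\eta(c_{r+1})$. Using separation, we get
$$\Theta=\frac{2\sinh s}{\eta(c_{r+1})}\left(1-\frac{\sinh^2\tau}{\sinh^2s}+o(1)\right).$$
The last factor is within $1/10$ of $1$, and $|\eta(c_{r+1})|$ is comparable to $m_r$ with absolute constants. Hence $U^2-1=-4\Theta(1+o(1))$ is bounded away from $0$ and has winding number $1$ along $|s|=1/2$. Also, $U^{\pm1}$ and $V^{\pm1}$ are bounded and holomorphic for $s$ in the annulus and $|\tau|<1/10$. The bounds are uniform in $r$, because $\sum_{k\leq r}|\alpha_k|$ and $\sum_{k>r}|c_k|$ are bounded and the factors $e^{2s}$ cancel in pairs. Cauchy's estimate then gives $\Psi=O(1)$ on $|s|=1/2$.

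The function $U^2-1$ has $2r$ poles in $|s|<1/2$, counted with multiplicity. So it has exactly $2r+1$ zeros there. These are $0,\pm T_1,\dots,\pm T_r$, and they are simple. Consequently, the only possible poles of $\Psi(s)/s$ in this disc are $0$ and the $\pm\alpha_k$.

\medskip
Near $s=0$, we have $\log U=-4F_0s+\cdots$ and $\log V=4F_1s+\cdots$. Thus
$$\omega_{\theta_0}=\frac{16}q\big(qF_0\dot F_1-(1+qF_1)\dot F_0\big)s+\dots=\frac{16}qF_0^2\dot E\,s+\cdots,$$
and $\Psi(0)=-\frac8qF_0\dot E$.

Near $s=\alpha_k$, one of $UV$ and $V/U$ is holomorphic in $(s,\tau)$ and non-zero. So the double poles in $\omega_\theta$ cancel, and $\omega_\theta$ has at most a simple pole. Since $U(\alpha_k)=0$, the polar part of $\Psi$ is that of
$$\omega_{\theta_1}-\omega_{\theta_0}=(\theta_1-\theta_0)\,\partial_\tau\log U.$$
Now $\theta_1-\theta_0=-4\chi/q$, and $\partial_\tau\log U$ has residue $-\dot\alpha_k$. The residue of $\Psi(s)/s$ at $\alpha_k$ is therefore $\frac{4\chi}q\dot\alpha_k/\alpha_k$. By parity, it is the same at $-\alpha_k$. Integrating along $|s|=1/2$, we obtain
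$$-\frac8qF_0\dot E+\frac{8\chi}q\sum_{k=1}^r\frac{\dot\alpha_k}{\alpha_k}=O(1),$$
as required.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{theorempoles}]
Fix $r$. Write $e_r=E_r(0)$ and $F_{0,r}(\tau)\sim b_r\tau^{-2}$, with $b_r\neq0$. By Proposition~\ref{propidentity} and~\eqref{equationalpha}, $F_{0,r}\dot E_r\sim2r\chi/\tau$ as $\tau$ tends to $0$. Hence
$$E_r(\tau)-e_r\sim\frac{r\chi}{b_r}\tau^2.$$
Both $E_r$ and $F_{0,r}$ are even near $0$. So there is a meromorphic germ $\Phi_r$ at $e_r$ such that $F_{0,r}=\Phi_r\circ E_r$, and this germ has a simple pole with residue $r\chi$.

In particular, none of the functions $E_r$ is constant. We can thus join the open set of Lemma~\ref{lemmafirstchart} to a punctured neighborhood of $0$ in $\Omega_r$, through the overlaps of Proposition~\ref{propgluing}, while avoiding the critical points of $E$. Along this path $F_0$ is locally a holomorphic function of $E$, and it continues $F$ to $\Phi_r$.
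\end{proof}

A D-finite function can have poles with infinitely many different residues on different sheets above the same point. To exclude this, we show that $\Phi_{r+1}$ is reached from $\Phi_r$ along a very short path.

\begin{proof}[Proof of Theorem~\ref{maintheorem}]
For $r\geq2$, we have $\eta(c_1)=o(1)$ throughout the chart, so $|E_r|\leq3q+1$ on $\Omega_r$ by~\eqref{equationsizeF}. By Proposition~\ref{propidentity} and~\eqref{equationalpha}, $|\dot E_r|\lesssim r^22^{-r}$ for $|\tau|\leq1/20$. Recall that $\Omega_r$ is connected and depends only on the parity of $r$. By Vitali's theorem, along each parity, $\dot E_r$ tends to $0$ uniformly on compact subsets of this domain.

Join $0$ to $\tau_r^*$ in $\Omega_r$. Then join the corresponding point of $\Delta_{r+1}$ to $0$ in $\Omega_{r+1}$. These paths can be chosen with bounded length, in compact sets that depend only on the parity of $r$. Let $\gamma_r$ be their concatenation. It follows that the diameter of the image of $\gamma_r$ under $E$ tends to $0$ as $r$ tends to infinity.

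Assume that $G$ is D-finite. Then $F$ satisfies a linear differential equation with polynomial coefficients, and so do all its continuations $\Phi_r$. Let $Z$ be the finite set of zeros of the leading coefficient. Solutions are holomorphic outside $Z$, so $e_r\in Z$ for every $r$. Choose $d>0$ smaller than the distance between any two distinct points of $Z$, and let $B_r$ be the open disc of center $e_r$ and radius $d$. The germ $\Phi_r$ continues along every path in $B_r\setminus\{e_r\}$ and has trivial monodromy around $e_r$. So it extends to a meromorphic function on $B_r$, whose only pole is $e_r$.

For large $r$, the function $E$ maps $\gamma_r$ into $B_r$. By the identity theorem, the relation $F_0=\Phi_r(E)$ then holds in a neighborhood of the whole path. At its end $F_0$ has a pole, so $e_{r+1}=e_r$ and $\Phi_{r+1}=\Phi_r$. Comparing residues gives $(r+1)\chi=r\chi$, which is impossible since $\chi<0$.
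\end{proof}

\end{document}
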